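# Aspherical manifolds that bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed aspherical manifold is a boundary whenever its fundamental group has a finitely generated nilpotent normal subgroup containing its own centralizer. In particular, every closed aspherical manifold with virtually solvable fundamental group bounds, and so do infrasolvmanifolds of all dimensions. The proof follows a nonzero cobordism invariant through a sequence of twisted reflections, resembling a method of Chen for hyperbolic manifolds.

## 1. Introduction

A closed smooth manifold *bounds* if it is the boundary of a compact manifold. By Thom's theorem [24], this happens exactly when its Stiefel–Whitney numbers vanish. Asphericity alone does not restrict these numbers [8], and Chen [5] constructed closed hyperbolic manifolds that do not bound.

Normal subgroups of the fundamental group do impose restrictions. By theorems of Gottlieb [12] and Rosset [20], a closed aspherical $n$-manifold whose fundamental group has a nontrivial abelian normal subgroup has Euler characteristic zero, so $w_n=0$. The other Stiefel–Whitney numbers need not vanish (see Section 5.5).

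Their vanishing has mostly been studied for virtually nilpotent groups. Hamrick and Royster [13], building on Gordon [11], proved that flat manifolds bound. Farrell and Zdravkovska [9], and independently Yau, conjectured the same for almost flat manifolds. Cases with restricted holonomy or dimension are treated in [9, 26, 7, 14].

Less is known for solvable groups. Hillman [15] asked whether all $4$-dimensional infrasolvmanifolds bound, and Thuong [25] proved that they do. (The earlier preprint [16] announces a counterexample; that claim is incompatible with Thuong's theorem and with ours.) We have found no general result in higher dimensions.

Here we give a criterion that applies to arbitrary aspherical manifolds.

**Theorem 1.1.** *Let $M$ be a closed connected aspherical $n$-manifold with fundamental group $\Gamma$. Let $\Lambda\ne1$ be a finitely generated nilpotent normal subgroup, and set $Q=\Gamma/\Lambda$. Suppose that:*

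1. *$Q$ has finite virtual cohomological dimension;*
2. *every involution of $Q$ acts nontrivially on $H_1(\Lambda;\mathbb Q)$.*

*Then the map $H^n(Q;\mathbb Z_2)\to H^n(M;\mathbb Z_2)$ is zero, and $M$ bounds.*

Condition (2) cannot be dropped. Both conditions can be arranged in the following situation.

**Corollary 1.2.** *Let $M$ be a closed connected aspherical manifold of positive dimension. If $\pi_1(M)$ has a finitely generated nilpotent normal subgroup that contains its own centralizer, then $M$ bounds. In particular, $M$ bounds if $\pi_1(M)$ is virtually solvable.*

This settles the question for infrasolvmanifolds in every dimension. It covers the cusp sections of Hilbert modular manifolds and all closed flat Lorentzian manifolds, the latter being aspherical with virtually polycyclic fundamental group [4, 10]. Almost flat manifolds are the special case in which $Q$ is finite. In general $Q$ may be far from solvable: the corollary applies to any extension of $\mathbb Z^k$ by a subgroup of $\mathrm{GL}_k(\mathbb Z)$, with its natural action, that is the fundamental group of a closed aspherical manifold.

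The proof resembles the argument of [5]. There, a manifold is embedded in the fixed set of a reflection, the embedding is twisted by an involution, and projective bundles are used to keep a fixed-point invariant nonzero from one step to the next. We use that twist once, along with the same projective bundle reduction, in an argument by contradiction.

We first replace $M$ by a manifold fibred in nilmanifolds over an orbifold. Given a submanifold $Y$ with nonzero invariant, we embed it as the fixed set of a reflection $\tau$. The invariant then passes to the fixed set of a twisted reflection $\tau h$, where $h$ is a deck involution. After enough steps, a product of these deck transformations has a fixed point.

Two further ingredients come from earlier work. The first step uses the translational involutions of [11, 13, 9, 7]. The last step is a shortest-cycle argument, of the kind used to recognize Bott towers [19].

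We leave two questions open.

**Question 1.3.** Can condition (1) be removed from Theorem 1.1?

**Question 1.4.** Does every closed aspherical manifold of positive dimension with amenable fundamental group bound?

### Structure of the paper

Section 2 introduces Seifert spaces. Section 3 compares the fixed set of a reflection with those of its twists. In Section 4 we construct the reflections and describe the effect of twisting. Section 5 proves the vanishing theorem, first for Seifert spaces and then for aspherical manifolds.

Manifolds and actions are smooth. Homology and cohomology have $\mathbb Z_2$ coefficients unless stated otherwise.

## 2. Seifert spaces

Let $\Lambda\neq 1$ be a finitely generated torsion-free nilpotent normal subgroup of a countable group $\Gamma$, and let $Q=\Gamma/\Lambda$. Let $N$ be the simply connected nilpotent Lie group containing $\Lambda$ as a lattice. Conjugation by $\gamma\in\Gamma$ extends to an automorphism $c_\gamma$ of $N$. We use the standard facts on lattices and rational subgroups in [21, Chapter II].

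The following notion is a form of the injective Seifert fiberings of [18].

**Definition 2.1.** A *Seifert space* is a manifold $\Gamma\backslash P$, where $P\to W$ is a principal $N$-bundle, with $N$ acting on the left, and:

- $\Gamma$ acts freely on $P$, extending the action of $\Lambda<N$;
- $\gamma(np)=c_\gamma(n)\gamma(p)$ for all $\gamma\in\Gamma$, $n\in N$, $p\in P$;
- the induced action of $Q$ on $W$ is proper, though possibly not effective.

Set $X=\Lambda\backslash P$. This is a bundle over $W$ with compact fibre $\Lambda\backslash N$. The group $Q$ acts freely on $X$, with quotient $\Gamma\backslash P$.

**Lemma 2.2.** *If $\Gamma$ is torsion-free and $Q$ has finite virtual cohomological dimension, there is a Seifert space with $P$ and $W$ contractible.*

*Proof.* We use Serre's coinduction argument [23]. The Lie group
$$G=(N\rtimes\Gamma)/\{(\lambda^{-1},\lambda):\lambda\in\Lambda\}$$
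has identity component $N$ and component group $Q$, and contains $\Gamma$ as a discrete subgroup. Let $Q_0<Q$ have finite index and finite cohomological dimension, and let $G_0<G$ be its preimage.

Some manifold is a $K(Q_0,1)$. Since $BG_0\to BQ_0$ is a weak equivalence, this manifold carries a principal $G_0$-bundle with contractible total space $P_0$. Let $P$ be the space of $G_0$-equivariant maps $G\to P_0$, which is a finite power of $P_0$.

Then $G_0$ acts freely and properly on $P$, so $G$ acts properly. Being torsion-free, $\Gamma$ acts freely. Take $W=N\backslash P$. ∎

### 2.1. Translations along the fibres

The adjoint bundle $P\times_N N\to W$ is a bundle of groups. It acts on the right on the fibres of $P$ by $p\cdot[p,n]=np$, and hence on the fibres of $X$. Let $\mathfrak n\to W$ be its bundle of Lie algebras. For $x\in X_w$ and $v\in\mathfrak n_w$, we write $xe^v$ for the translate of $x$ by $\exp v$. The group $Q$ acts on $\mathfrak n$, and
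$$h(xe^v)=h(x)e^{hv}\qquad(h\in Q).\tag{1}$$
In particular, $TX$ is equivariantly isomorphic to the pullback of $TW\oplus\mathfrak n$.

The stabilizer $Q_w$ acts on $\mathfrak n_w/[\mathfrak n_w,\mathfrak n_w]\cong H_1(\Lambda;\mathbb R)$ in the natural way. So condition (2) of Theorem 1.1 implies that every involution in $Q_w$ acts nontrivially on $\mathfrak n_w$.

The stabilizer of $x\in X_w$ in $\exp\mathfrak n_w$ is a lattice, and defines a $\mathbb Q$-form of $\mathfrak n_w$. We call vectors and subspaces *$x$-rational* if they are rational for this form. We will use three facts.

- **(R1)** The forms at $x$ and $xe^v$ differ by $\operatorname{Ad}(e^v)$. They coincide if $v$ is $x$-rational.
- **(R2)** An element $h\in Q$ carries the form at $x$ to the form at $hx$.
- **(R3)** Let $\sigma$ be a section of $X$ over a ball $U$ in a submanifold of $W$. A lift of $\sigma$ to $P$ trivializes $X|_U$ and $\mathfrak n|_U$. In this trivialization, any subbundle of $\mathfrak n|_U$ whose fibres are $\sigma(w)$-rational is constant.

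The last fact holds because there are only countably many rational subspaces.

## 3. Projective bundles and twisted reflections

Let a discrete group $H$ act properly on a connected manifold $B$, with compact quotient. Write $H^H_*(B)$ and $H_H^*(B)$ for Borel equivariant homology and cohomology.

**Definition 3.1.** Let $Y\to B$ be an equivariant proper submersion, with $H$ acting freely on $Y$. We call $Y$ *essential* if the fundamental class of the closed manifold $Y/H$ has nonzero image under
$$H_*(Y/H)=H^H_*(Y)\longrightarrow H_*^H(B).$$

Let $\nu$ be a bundle of rank $k\ge1$ over a closed manifold $F$, and let $t\in H^1(\mathbb P(\nu))$ be the tautological class. The projective bundle relation gives
$$\langle a\,t^i,[\mathbb P(\nu)]\rangle=\langle a\,\overline w_{i-k+1}(\nu),[F]\rangle\qquad(a\in H^*(F)),\tag{2}$$
where the $\overline w_j$ are the dual Stiefel–Whitney classes and vanish for $j<0$. This is the reduction used in [5, Section 3.2]. We combine it with the Conner–Floyd fixed-point argument [6].

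**Proposition 3.2.** *Let $Z\to B$ be an equivariant proper submersion, with $H$ acting freely on $Z$. Let $\tau$ be an involution of $Z$ that commutes with $H$ and covers the identity of $B$. For $h\in H$ with $h^2=1$, set $Z_h=\operatorname{Fix}(\tau h)$. Assume that:*

- *the vertical tangent bundle of $Z$ is pulled back from an $(H\times\langle\tau\rangle)$-equivariant bundle over $B$;*
- *no $Z_h$ has interior points;*
- *$Z_1$ is essential.*

*Then there are an involution $h\in H$ and a component $B'$ of $B^h$ such that $Z_h|_{B'}\to B'$ is essential for $H'$, the stabilizer of $B'$ in the centralizer of $h$.*

*Proof.* Set $G=H\times\langle\tau\rangle$. Since $H$ acts freely, the sets $Z_h$ are disjoint, and $G$ acts freely on their complement. The fixed set of $\tau$ on $Z/H$ is the disjoint union of the closed manifolds
$$F_{h,B'}=(Z_h|_{B'})/H',$$
where $(h,B')$ runs over representatives of the $H$-orbits of such pairs, including $(1,B)$.

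The map $Z_h|_{B'}\to B'$ is a proper submersion. If its domain is nonempty, it is onto, and so $B'/H'$ is compact. Its domain has normal bundle equal to the $(-1)$-eigenbundle of $\tau h$ on $TZ$, which is pulled back from an $H'$-equivariant bundle over $B'$. Hence the normal bundle $\nu_{h,B'}$ of $F_{h,B'}$ has Stiefel–Whitney classes coming from $H^*_{H'}(B')$.

Remove invariant open tubular neighbourhoods of the $Z_h$ and divide by $G$. The result is a compact manifold that maps to the Borel construction $EG\times_GB$. Its boundary is the union of the $\mathbb P(\nu_{h,B'})$. Therefore
$$\sum_{(h,B')}\langle\xi,[\mathbb P(\nu_{h,B'})]\rangle=0\qquad\text{for all }\xi\in H_G^{\dim Z-1}(B).\tag{3}$$

Since $\tau h$ acts trivially on $B'$, the class $\xi$ restricts to an element of
$$H^*_{H'\times\langle\tau h\rangle}(B')=H^*_{H'}(B')[t],$$
and $t$ pulls back to the tautological class of $\mathbb P(\nu_{h,B'})$. By (2), the corresponding term of (3) is the value on $F_{h,B'}$ of a class in $H^*_{H'}(B')$. So it vanishes unless $Z_h|_{B'}$ is essential.

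Let $m\geq1$ be the codimension of $Z_1$. Choose $f\in H_H^*(B)$ with $\langle f,[Z_1/H]\rangle=1$, and take $\xi=ft^{m-1}\in H_H^*(B)[t]=H_G^*(B)$. The term of (3) with $h=1$ equals $1$, so some other term is nonzero. ∎

## 4. Mirror embeddings

Fix a Seifert space, with the notation of Section 2. We now describe the submanifolds of $X$ to which Proposition 3.2 will be applied.

**Definition 4.1.** A *configuration* consists of:

- a subgroup $H\le Q$ and a connected $H$-invariant submanifold $B\subset W$, with $B/H$ compact;
- an $H$-invariant bundle of subalgebras $\mathfrak y\subset\mathfrak n|_B$;
- an $H$-invariant submanifold $Y\subset X|_B$, such that $Y\to B$ is a proper submersion and the components of each fibre $Y_w$ are orbits of $\exp\mathfrak y_w$;
- nonzero $H$-invariant subbundles $R_1,\dots,R_\ell\subset\mathfrak n|_B$, with $\ell\ge1$, called *blocks*.

These data must satisfy the following conditions.

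- **(C1)** $Y$ is essential.
- **(C2)** The sum $\mathfrak y\oplus R_1\oplus\dots\oplus R_\ell$ is direct, and
$$[R_i,\mathfrak y]=0,\qquad[R_i,R_i]\subset\mathfrak y,\qquad[R_i,R_k]=0\quad(i\ne k).$$
- **(C3)** Each $R_{i,w}$ is $x$-rational for every $x\in Y_w$.
- **(C4)** If $x\in Y_w$, $v\in R_{i,w}$ and $xe^{2v}=x$, then $xe^v\in Y$.
- **(C5)** For every $w\in B$, no involution in $H_w$ acts trivially on the fibre of $\mathfrak y\oplus R_1\oplus\dots\oplus R_\ell$ at $w$.

Note that $\mathfrak y_w$ is $x$-rational for $x\in Y_w$, because the orbit of $x$ is compact. By the Jacobi identity, $[R_i,R_i]$ commutes with $\mathfrak y$ and with every block.

Fix an index $j$. Let $\theta$ be the automorphism of $\mathfrak y\oplus R_j$ equal to $1$ on $\mathfrak y$ and to $-1$ on $R_j$. The reflection suggested by $\theta$ need not exist inside $X$, so we realize it in $X\times X$. Define
$$Z=\{(xe^v,xe^{-v}) : w\in B,\ x\in Y_w,\ v\in R_{j,w}\},\qquad\tau(z,z')=(z',z).$$
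The group $H$ acts diagonally on $Z$, freely and commuting with $\tau$. An element $m\in\exp(\mathfrak y\oplus R_j)_w$ acts on the right on $Z_w$ as $(m,\theta m)$.

**Lemma 4.2.** *The set $Z$ is a manifold, and $Z\to B$ is a proper submersion. Its vertical tangent bundle is the pullback of $\mathfrak y\oplus R_j$, on which $\tau$ acts by $\theta$. The fixed set of $\tau$ is the diagonal copy of $Y$.*

*Proof.* The last statement is (C4).

Over a ball $U\subset B$, each of the finitely many components of $Y|_U$ has the form $\sigma\exp\mathfrak y$ for a section $\sigma$. So $Z|_U$ is a finite union of sets
$$T_\sigma=\{(\sigma m,\sigma\,\theta m):m\in\exp(\mathfrak y\oplus R_j)\}.$$
By (R3), the subspaces $\mathfrak y$ and $R_j$ are constant and rational in the trivialization given by $\sigma$. Thus $T_\sigma$ is the product of $U$ with a compact orbit of a rational subgroup of $N\times N$.

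It remains to show that two such sets are disjoint or equal. Suppose $T_\sigma$ and $T_{\sigma'}$ meet over $w$. Then $(\sigma'(w),\sigma'(w))\in T_\sigma$, so
$$\sigma'(w)=\sigma(w)ye^v,\qquad \sigma(w)e^{2v}=\sigma(w),$$
for some $y\in\exp\mathfrak y_w$ and $v\in R_{j,w}$. Extend $y$ and $v$ as constants in the trivialization. Then $\sigma e^{2v}=\sigma$ on all of $U$, so the section $\sigma''=\sigma ye^v$ lies in $Y$ by (C4). It lies in the same component of $Y|_U$ as $\sigma'$, and $(\sigma'',\sigma'')$ lies in $T_\sigma$. Hence $T_{\sigma'}=T_{\sigma''}=T_\sigma$. ∎

### 4.1. Twisting the embedding

Let $h\in H$ be an involution. Over $B^h$, superscripts $\pm$ denote eigenbundles of $h$. We set
$$\mathfrak y'=\mathfrak y^+\oplus R_j^-,$$
$$R_0=\{v\in\mathfrak y^-:[v,\mathfrak y^+]=0\},\qquad R_i'=\{v\in R_i^+:[v,R_i^-]=0\}\quad(1\le i\le\ell).$$

**Proposition 4.3.** *Given a configuration and an index $j$, there are an involution $h\in H$ and a component $B'$ of $B^h$ with the following properties. We have $R_j^+\ne0$ over $B'$, and there is a configuration over $B'$ with subalgebra bundle $\mathfrak y'$ and submanifold*
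$$Y'=\{xe^qe^r : x\in Y|_{B'},\ q\in R_j^+,\ r\in R_j^-,\ hx=xe^{2q}\}.\tag{4}$$
*Its blocks are the nonzero members of the list*
$$R_0,\qquad R_i'\ \ (1\le i\le\ell),\qquad R_i^-\ \ (i\ne j).\tag{5}$$

*Proof.* **The twisted fixed set.** Let $h\in H$ be any involution. A pair $(z,z')\in Z$ is fixed by $\tau h$ exactly when $z'=hz$. So the first projection embeds $Z_h$ in $X$.

Since $[R_j,R_j]\subset\mathfrak y$ is central in $\mathfrak y\oplus R_j$, every point of $Z$ over $B^h$ can be written as $(xe^qe^r,xe^{-q}e^{-r})$, with $x\in Y$, $q\in R_j^+$ and $r\in R_j^-$. By (1), this point is fixed by $\tau h$ if and only if $hx=xe^{-2q}$. Applying $h$ shows that this is equivalent to $hx=xe^{2q}$. In that case
$$xe^{4q}=x,\qquad q\ne0,\tag{6}$$
the inequality because $h$ acts freely.

Thus $R_j^+\ne0$ wherever $Z_h$ is nonempty. As $\theta h=-1$ on $R_j^+$, the set $Z_h$ has no interior. Neither does $Z_1$, since $R_j\neq0$.

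Proposition 3.2 now provides $h$, $B'$ and $H'$ for which the manifold (4) is essential. This gives (C1) for the group $H'$. The vertical tangent bundle of $Y'$ is the $(+1)$-eigenbundle of $\theta h$, which is $\mathfrak y'$. The $(-1)$-eigenbundle is $\mathfrak y^-\oplus R_j^+$.

**Condition (C2).** This follows directly from the old condition (C2) and the definitions. At least one member of (5) is nonzero. Indeed, if $R_j'=0$, then $[R_j^+,R_j^-]$ is nonzero and is contained in $R_0$.

**Condition (C3).** Let $z=xe^qe^r$ be as in (4). By (6), the vector $q$ is $x$-rational. By (R1) and (R2), the $\mathbb Q$-forms at $x$, $xe^q$ and $hx$ agree, and $h$ preserves this form. So $\mathfrak y^\pm$, all the $R_i^\pm$, and all members of (5) are $xe^q$-rational.

The automorphism $\operatorname{Ad}(e^r)$ fixes every member of (5) pointwise. It also commutes with $\theta h$ on $\mathfrak y\oplus R_j$. Hence the members of (5), together with $\mathfrak y'$ and $\mathfrak y^-\oplus R_j^+$, are $z$-rational.

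We must also check that the members of (5) are subbundles. Apply (R3) to a local section of $Y'$. The bundles $\mathfrak y'$, $\mathfrak y^-\oplus R_j^+$ and $R_i^\pm$ for $i\ne j$ become constant. So do the $R_i'$ for $i\ne j$, and the centralizer of $\mathfrak y'$ in $\mathfrak y^-\oplus R_j^+$, which is $R_0\oplus R_j'$. Each of $R_0$ and $R_j'$ is the kernel of a bundle map, so its rank is upper semicontinuous. The sum of the two ranks is constant, hence so is each rank.

**Condition (C4).** Let $z\in Y'$, and suppose $ze^{2v}=z$.

If $v$ lies in $R_0$ or $R_j'$, then $\theta v=-hv$. Translating $(z,hz)\in Z$ by $e^v$ gives the point
$$(ze^v,\,h(z)e^{-hv})=(ze^v,\,h(ze^{-v}))=(ze^v,\,h(ze^v))$$
of $Z$. So $ze^v\in Y'$.

If $v\in R_i^\pm$ with $i\ne j$, write $z=xe^qe^r$ as in (4). Since $v$ commutes with $q$ and $r$, we have $xe^{2v}=x$. Thus $x_1=xe^v$ lies in $Y$, and
$$hx_1=xe^{2q}e^{\pm v}=x_1e^{2q}.$$
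So $ze^v=x_1e^qe^r\in Y'$.

**Condition (C5).** Suppose an involution $k\in H'_w$ acts trivially on $\mathfrak y'_w$ and on all new blocks. It commutes with $h$. Its $(-1)$-eigenspace in $\mathfrak y^-_w$ is invariant under $\operatorname{ad}\mathfrak y_w^+$. If this eigenspace were nonzero, it would meet $R_0$ nontrivially by Engel's theorem. So $k$ is trivial on $\mathfrak y_w$.

The element $k$ is also trivial on every $R_i^-$, including $R_j^-\subset\mathfrak y'$. Suppose $v\in R_i^+$ and $kv=-v$. Then $k$ both negates and fixes $[v,R_i^-]\subset\mathfrak y$. Hence $v\in R_i'$, and so $v=0$. Thus $k$ is trivial on all the old blocks, contradicting the old condition (C5). ∎

## 5. Manifolds that bound

We first prove the result for Seifert spaces, which need not be aspherical.

**Theorem 5.1.** *Let $X/Q$ be a closed Seifert space with base $W$. Suppose that every involution of $Q$ acts nontrivially on $H_1(\Lambda;\mathbb Q)$. Then $[X/Q]$ maps to zero in $H_*^Q(W)$. In particular, $X/Q$ bounds.*

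The second statement follows from the first, since the tangent bundle is pulled back from $TW\oplus\mathfrak n$. For the first, we assume that the class is nonzero and derive a contradiction.

### 5.1. A starting configuration

**Lemma 5.2.** *Under the hypotheses of Theorem 5.1, if $[X/Q]$ has nonzero image in $H_*^Q(W)$, then a configuration exists.*

*Proof.* The group $Z(\Lambda)/2Z(\Lambda)$ has an odd number of nonzero elements. So one of them, represented by $\lambda\in Z(\Lambda)$, has a stabilizer $Q_1$ of odd index in $Q$. The covering $X/Q_1\to X/Q$ has odd degree, so $[X/Q_1]$ has nonzero image in $H^{Q_1}_*(W)$. Hence $X|_B$ is essential for some component $B$ of $W$ and its stabilizer $H$ in $Q_1$.

Left multiplication by the central element $\lambda^{1/2}\in N$ induces a free involution $s$ of $X$. It commutes with right translations and, by the choice of $\lambda$, with $H$.

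Cut $X|_B\times S^1$ along one mirror of the reflection of $S^1$, and reglue by $s$. This is the twist of [5, Section 4.1]. Explicitly, set
$$Z=(X|_B\times\mathbb R)/\big((x,t)\sim(sx,t+2)\big),\qquad\tau(x,t)=(x,-t).$$
Then $Z_1=X|_B\times\{0\}$, and $Z_h=\operatorname{Fix}(sh)|_B\times\{1\}$ for every involution $h\in H$. The vertical tangent bundle is pulled back from $\mathfrak n\oplus\mathbb R$. Proposition 3.2 gives $h$, $B'$ and $H'$ for which $Y=\operatorname{Fix}(sh)|_{B'}$ is essential.

Over $B'$, take $\mathfrak y=\mathfrak n^+$ and the single block
$$R=\{v\in\mathfrak n^-:[v,\mathfrak n^+]=0\}.$$
We have $\mathfrak n^-\ne0$ by hypothesis, so $R\ne0$ by Engel's theorem. Condition (C2) is clear.

For $x\in Y$, the points $hx=sx$ and $x$ have the same stabilizer under right translation. So $\mathfrak n^\pm$ and $R$ are $x$-rational. This gives (C3), and $R$ is a subbundle by (R3).

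If $v\in R$ and $xe^{2v}=x$, then $sh(xe^v)=xe^{-v}=xe^v$, which gives (C4).

Finally, an involution in $H'_w$ that is trivial on $\mathfrak n^+$ and on $R$ is trivial on $\mathfrak n^-$, again by Engel's theorem. The hypothesis excludes this, which gives (C5). ∎

### 5.2. Iterating the twist

*Proof of Theorem 5.1.* By Lemma 5.2, it suffices to show that no configuration exists. Suppose one does. Call a configuration *extremal* if:

1. the rank of $\mathfrak y\oplus R_1\oplus\dots\oplus R_\ell$ is minimal;
2. subject to this, $\ell$ is maximal;
3. subject to both, the rank of $\mathfrak y$ is maximal.

Apply Proposition 4.3 to an extremal configuration and any index $j$. The total rank cannot drop, so $R_0=\mathfrak y^-$ and $R_i'=R_i^+$ for all $i$. In particular $R_j'\neq0$, and each old block gives at least one new block.

The number of blocks cannot grow. So $\mathfrak y^-=0$, and $h$ acts by a sign on each $R_i$ with $i\ne j$. The rank of $\mathfrak y$ cannot grow either, so $R_j^-=0$.

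The new configuration is therefore extremal, and its bundles are the restrictions of the old ones. It has
$$Y'=\{xe^q:x\in Y|_{B'},\ q\in R_j,\ hx=xe^{2q}\}.\tag{7}$$
The involution $h$ acts trivially on $\mathfrak y$ and $R_j$, and by a sign on every block. By (C5), at least one of these signs is $-1$.

Call a point $x\in Y_w$ *$i$-marked* if there are $a\in Q_w$ and $v\in R_{i,w}$ such that:

- $ax=xe^v$;
- $a$ acts by a sign on each block at $w$, and at least one sign is $-1$.

Every point $z=xe^q$ in (7) is $j$-marked, because $hz=ze^{2q}$.

Moreover, if $x$ is $i$-marked for some $i\ne j$, then so is $z$. To see this, let $a$ and $v$ witness the mark at $x$. If $a$ acts trivially on $R_j$, then $az=ze^v$. Otherwise,
$$ha\,z=h(xe^ve^{-q})=xe^{2q}e^{\pm v}e^{-q}=ze^{\pm v},$$
and $ha$ acts by signs on the blocks, with sign $-1$ on $R_j$.

Now perform the twist for $j=1,\dots,\ell$ in turn. The final manifold is essential, hence nonempty. Any point $x$ of it is $i$-marked for every $i$, say
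$$a_ix=xe^{v_i},\qquad v_i\in R_i.$$

Form a directed graph on $\{1,\dots,\ell\}$, with an arrow $i\to k$ when $a_i$ acts by $-1$ on $R_k$. Loops are allowed. Every vertex has an outgoing arrow, so there is a directed cycle. Let $I$ be the vertex set of a shortest one. Each $k\in I$ receives exactly one arrow from $I$, since any extra arrow would give a shorter cycle.

Hence $a=\prod_{i\in I}a_i$, taken in any order, acts by $-1$ on $R_k$ for every $k\in I$. In particular $a\ne1$. Distinct blocks commute, so (1) gives $ax=xe^v$ with $v=\sum_{i\in I}\pm v_i$. Then
$$a(xe^{v/2})=xe^ve^{-v/2}=xe^{v/2}.$$
This is impossible, because $Q$ acts freely on $X$. ∎

### 5.3. Aspherical manifolds

The manifold in Theorem 1.1 is not assumed to be a Seifert space. We compare it with the homotopy equivalent, possibly open, Seifert space $M'=\Gamma\backslash P$ of Lemma 2.2.

Write $\dim M'=n+c$, and identify $H^*(M)=H^*(\Gamma)=H^*(M')$. Let $U\in H^c_{\mathrm{cpt}}(M')$ be the Poincaré dual of $[M]\in H_n(M')$, so that
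$$\langle x,[M]\rangle=\int_{M'}xU\qquad(x\in H^*(\Gamma)).$$
Set
$$\mathcal H^*=\varinjlim_K H_Q^*(W,W\setminus K),$$
where $K$ runs over the closed $Q$-invariant subsets of $W$ with compact quotient. Since $W$ is contractible, this is a module over $H_Q^*(W)=H^*(Q)$.

**Lemma 5.3.** *The module $\mathcal H^*$ is free on one generator $u$ of degree $c$, and $u$ pulls back to $U$.*

*Proof.* Let $\widetilde K\subset P$ be the preimage of $K$. As $\Lambda\backslash N$ is compact, these sets are cofinal among the closed $\Gamma$-invariant sets with compact quotient.

Let $L$ be the $\Gamma$-module of all functions $\Gamma\to\mathbb Z_2$. We use the contractibility of $N$, and then Poincaré duality on $M'$ and on $M$:
$$\varinjlim H^i(W,W\setminus K)\cong\varinjlim H^i(P,P\setminus\widetilde K)\cong H^i_{\mathrm{cpt}}(M';L)\cong H_{n+c-i}(\Gamma;L)\cong H^{i-c}(\Gamma;L).$$
By Shapiro's lemma, this group is $\mathbb Z_2$ for $i=c$ and zero otherwise.

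The groups $\Gamma$ and $\Lambda$ are of type $FP_\infty$, hence so is $Q$ [3, Proposition 2.7]. So the cohomology of $Q$ and of $\Gamma$ commutes with direct limits of coefficients. We may therefore pass to the limit in the spectral sequence
$$H^p(Q;H^i(W,W\setminus K))\Rightarrow H_Q^{p+i}(W,W\setminus K)$$
and in its analogue for $\Gamma$ and $P$. Both limits are concentrated in the row $i=c$.

This identifies the pullback $\mathcal H^*\to H^*_{\mathrm{cpt}}(M')$ with the inflation map $H^{*-c}(Q)\to H^{*-c}(\Gamma)$, compatibly with the module structures. The class $u$ corresponding to $1$ pulls back to the nonzero element of $H^c_{\mathrm{cpt}}(M')$, which is $U$. ∎

*Proof of Theorem 1.1.* We first show that the Stiefel–Whitney classes of $M$ come from $Q$. This holds for $M'$, whose tangent bundle is pulled back from $TW\oplus\mathfrak n$. So it also holds for the total Wu class $v(M')$.

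By Lemma 5.3, we have $\mathrm{Sq}^{-1}u=\omega u$ for some $\omega\in\prod_iH^i(Q)$. For $x\in H^*(\Gamma)$, Wu's formula on $M'$ gives
$$\langle\mathrm{Sq}\,x,[M]\rangle=\int_{M'}\mathrm{Sq}(x\,\omega U)=\int_{M'}v(M')\,x\,\omega U=\langle v(M')\,\omega\,x,[M]\rangle.$$
Thus $v(M)=v(M')\,\omega$, and $w(M)=\mathrm{Sq}\,v(M)$ comes from $Q$.

It remains to show that $\langle f,[M]\rangle=0$ for every $f\in H^n(Q)$. Represent $u$ by a class in $H_Q^c(W,W\setminus K)$. Choose a smooth invariant function $\rho\colon W\to[0,\infty)$ that is proper on $W/Q$, and a regular value $r>\max_K\rho$. The double
$$\widehat W=\{(w,t)\in W\times\mathbb R:\rho(w)+t^2=r\}$$
is a manifold on which $Q$ acts properly with compact quotient. Pulling $P$ back to $\widehat W$ gives a closed Seifert space $\widehat M$.

The half $\{t>0\}$ of $\widehat W$ is a copy of $\{\rho<r\}$. By excision, $u$ defines a class $\widehat u\in H_Q^c(\widehat W)$ supported in this half. Theorem 5.1 gives
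$$\langle f,[M]\rangle=\int_{M'}fU=\langle f\widehat u,[\widehat M]\rangle=0.$$
Hence all Stiefel–Whitney numbers of $M$ vanish, and $M$ bounds. ∎

### 5.4. Solvable groups

*Proof of Corollary 1.2.* The group $\Gamma=\pi_1(M)$ is nontrivial and torsion-free. Let $\Lambda_0$ be a finitely generated nilpotent normal subgroup containing its centralizer; then $\Lambda_0\ne1$. Let $\mathfrak n_0$ be its Lie algebra, and let $\Lambda\supset\Lambda_0$ be the kernel of the action of $\Gamma$ on $H_1(\Lambda_0;\mathbb Q)$.

The group $\Lambda$ acts trivially on the lower central quotients of $\mathfrak n_0$. So $\Lambda_0$ lies in a finite term of the upper central series of $\Lambda$. Also, $\Lambda/Z(\Lambda_0)$ is a unipotent group of automorphisms of $\mathfrak n_0$ that preserves the lattice spanned by $\log\Lambda_0$. Hence $\Lambda$ is finitely generated and nilpotent.

Since $\Lambda$ contains its centralizer, $Q=\Gamma/\Lambda$ embeds in $\operatorname{Out}(\Lambda)$. The outer automorphism group of a polycyclic group is arithmetic [1, Theorem 1.1], and so has finite virtual cohomological dimension [23]. This gives condition (1).

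Suppose that $\gamma^2\in\Lambda$ and that $\gamma$ acts trivially on $H_1(\Lambda;\mathbb Q)$. Then $\gamma$ acts unipotently on the Lie algebra of $\Lambda$, and hence on $H_1(\Lambda_0;\mathbb Q)$. Its square acts trivially there, so $\gamma$ does too, and $\gamma\in\Lambda$. This gives condition (2), and Theorem 1.1 applies.

Now let $\Gamma$ be virtually solvable. Solvable Poincaré duality groups are polycyclic [2], so $\Gamma$ has a normal polycyclic subgroup $\Gamma_0$ of finite index. Let $F$ be the Fitting subgroup of $\Gamma$, which is finitely generated and nilpotent, and let $C$ be its centralizer.

The Fitting subgroup of $\Gamma_0$ contains its centralizer in $\Gamma_0$ [22, Chapter 2], so $C\cap\Gamma_0\subset F$. Thus the centre of $C$ has finite index. By Schur's theorem $[C,C]$ is finite, hence trivial. So $C$ is abelian and normal, and $C\subset F$. The first part now applies to $\Lambda_0=F$. ∎

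**Remark 5.4.** Torsion-free elementary amenable groups of finite cohomological dimension are virtually solvable [17]. So Question 1.4 has a positive answer for elementary amenable groups.

### 5.5. Involutions that act trivially

We end by showing that condition (2) is needed.

**Proposition 5.5.** *There is a closed aspherical $5$-manifold that does not bound, whose fundamental group has a central subgroup $\Lambda\cong\mathbb Z$ satisfying condition (1).*

*Proof.* Let $S=T^2\#\mathbb{RP}^2$, and let $M$ be the mapping torus of the involution that swaps the factors of $S\times S$. The square of the stable letter generates a central subgroup $\Lambda$. The quotient is $(\pi_1S\times\pi_1S)\rtimes\mathbb Z_2$, which satisfies (1).

Reflection in the circle coordinate defines an involution of $M$ with two fixed components. One is $S\times S$, with trivial normal bundle. The other is the diagonal $S$, with normal bundle $TS\oplus\mathbb R$.

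Chen's formula [5, Theorem 3.3] computes the Stiefel–Whitney number $\varphi^5$, which detects the generator of the cobordism group in dimension $5$, as a sum over fixed components. A fixed surface contributes $w_1(\nu)^2$, and a fixed $4$-manifold with trivial normal bundle contributes $0$. Hence
$$\varphi^5[M]=w_1(S)^2[S]=\chi(S)\bmod2=1,$$
and $M$ does not bound. ∎
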